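# Continuous extension and limit sets for all taut foliations of closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a taut foliation of a closed hyperbolic 3-manifold has two-sided branching if and only if its leaves are uniformly quasiconvex in $\mathbb H^3$. Together with work of Calegari and Fenley on the other branching types, this shows that every taut foliation of such a manifold has the continuous extension property. It also shows that the limit set of a leaf is the whole sphere exactly when the foliation is $\mathbb R$-covered.

## 1. Introduction

Let $\mathcal F$ be a taut foliation of a closed hyperbolic 3-manifold $M=\mathbb H^3/\Gamma$. A *leaf* will mean a leaf of the lifted foliation of $\mathbb H^3$. By Candel's theorem [Can93], each leaf $\mu$ is intrinsically a hyperbolic plane, with a circle at infinity $\partial\mu$.

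The leaf space $L$ is a simply connected 1-manifold, possibly non-Hausdorff. Orient it. The foliation has *positive* (respectively *negative*) *branching* if some increasing (respectively decreasing) sequence of leaves has two limits. It is *$\mathbb R$-covered*, has *one-sided branching*, or has *two-sided branching* according as neither, one, or both occur.

Three questions about the asymptotic geometry of leaves have long been open.

1. **Continuous extension** [Cal03b, Question 10.2]. Does each inclusion $\mu\hookrightarrow\mathbb H^3$ extend continuously to $\mu\cup\partial\mu\to\mathbb H^3\cup S^2_\infty$?
2. **Limit sets** (Fenley [Fen98, Fen09]). Is the limit set of a leaf all of $S^2_\infty$ only when $\mathcal F$ is $\mathbb R$-covered?
3. **Asymptotic separation** [Cal03b, Question 10.1]. If $\mathcal F$ has two-sided branching, does some leaf have a hyperbolic half-space on each side?

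**Previous results.** Continuous extension was proved for fibrations by Cannon and Thurston [CT07] and for slitherings by Thurston [Thu97]. Fenley proved it for foliations almost transverse to a quasigeodesic pseudo-Anosov flow, including finite depth foliations [Fen09]. Fenley, Landry and Taylor recently refined that theorem [FLT26].

Transverse pseudo-Anosov flows were constructed for $\mathbb R$-covered foliations in [Cal00, Fen02], and for one-sided branching by Calegari [Cal03a]. Using them, Fenley settled questions 1 and 2 for these two types [Fen12]. He later treated the weak foliations of Anosov flows [Fen22]. For a general taut foliation, Calegari showed that almost every leafwise ray converges [Cal01a].

We settle the remaining case, two-sided branching. Write $[a,b]$ for the geodesic segment in $\mathbb H^3$ and $[a,b]_{\mathcal F}$ for the geodesic segment in a leaf.

**Theorem A.** *The following are equivalent.*

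1. *$\mathcal F$ has two-sided branching.*
2. *There is $Q$ such that, whenever $a,b$ lie on a common leaf, $[a,b]$ lies in the $Q$-neighbourhood of $[a,b]_{\mathcal F}$.*
3. *Some (equivalently, every) leaf is a quasiconvex subset of $\mathbb H^3$.*
4. *Some (equivalently, every) leaf has a hyperbolic half-space on each side.*

**Theorem B.** *Every taut foliation of a closed hyperbolic 3-manifold has the continuous extension property.*

**Theorem C.** *Some (equivalently, every) leaf has limit set $S^2_\infty$ if and only if $\mathcal F$ is $\mathbb R$-covered. If $\mathcal F$ has two-sided branching, there is $\epsilon>0$ such that every leaf has limit set of Hausdorff dimension at most $2-\epsilon$.*

No minimality or transverse smoothness is assumed. We do not construct a transverse pseudo-Anosov flow. Nor do we treat genuine laminations, for which question 1 is also posed in [Cal03b].

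**Method.** The main implication is (1)⇒(2) in Theorem A. If (2) fails, we span bad leafwise geodesics by discs ruled by leafwise geodesics (§4). Limits of these discs at suitable points are surfaces that we call funnels (§5). Funnels with different tips are disjoint. Their limits form a lamination with polygonal gaps, and this forces any two leaves to have a common lower bound (§6).

Several ideas come from earlier work. Markers and Lemma 2.1 are adapted from the leaf pocket theorem of Thurston and Calegari–Dunfield [CD03]. Ladders of geodesics go back to Mitra [Mit98]. Fenley [Fen22] uses limiting ruled "walls" to show that a non-quasigeodesic Anosov flow is $\mathbb R$-covered. The analysis of gaps is modelled on [GK98] and [Cal03a, §4].

## 2. Preliminaries

The theorems are unaffected by finite covers and isotopy. We therefore assume that $M$ is oriented, that $\mathcal F$ is co-oriented with smooth leaves [Cal01b], and that the leaves carry continuously varying hyperbolic metrics.

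Let $d$ be the distance in $\mathbb H^3$ and $d_{\mathcal F}$ the leafwise distance. Then $d\le\kappa d_{\mathcal F}$ for some constant $\kappa$. Let $\phi_s$ be the lift of a smooth positively transverse flow, and let $\mu(x)$ be the leaf through $x$. Transversals are topological transversals. Write $\mu<\nu$ if a positive transversal runs from $\mu$ to $\nu$. An *interval* is the set of leaves met by a transversal.

We use the following standard facts; see [Cal07].

- Leaves are properly embedded planes. A transversal meets a leaf at most once, and a leaf meets a foliation box in at most one plaque.
- Two connected open subsets of $L$ have connected intersection. A connected open subset containing no non-separated pair is an interval.
- There is no negative (positive) branching if and only if any two leaves have a common lower (upper) bound.
- Every leaf has a translate above, and a translate below, any given leaf.
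- Suppose that $x_n\to x$, $y_n\to y$ and $\mu(x_n)=\mu(y_n)$. Either $\mu(x)=\mu(y)$ and $[x_n,y_n]_{\mathcal F}\to[x,y]_{\mathcal F}$, or $\mu(x),\mu(y)$ are a non-separated pair and $d_{\mathcal F}(x_n,y_n)\to\infty$.

We also use a theorem of Gabai: a closed 3-manifold containing an essential lamination by planes is $T^3$ [Li02, Proposition 4.2]. Hence every nonempty closed $\Gamma$-invariant union of leaves contains a leaf with nontrivial stabilizer.

The circles $\partial\mu$ form a circle bundle over $L$, topologized by leafwise unit vectors along transversals. A *section* means a continuous section of this bundle over an interval. A *marker* is a section over a nondegenerate compact interval such that the leafwise rays to it from a transversal are uniform quasigeodesics of $\mathbb H^3$ with a common endpoint. That endpoint in $S^2_\infty$ is the *target* of the marker.

**Lemma 2.1.** *Fix a leaf $\mu$, a side of $\mu$, and a finite set $F\subset S^2_\infty$. Consider the markers with target outside $F$ whose interval contains $\mu$ and extends to that side. Their values are dense in $\partial\mu$.*

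*Proof.* Suppose $g\ne1$ stabilizes a leaf $\nu$, and let $\tau$ be a short transversal starting on $\nu$. After replacing $g$ by $g^{-1}$ if necessary, every leaf meeting $\tau$ meets $g\tau$, and hence every $g^k\tau$ with $k\ge0$. Join these intersection points in order by leafwise geodesics. The resulting paths vary continuously and are uniform quasigeodesics of $\mathbb H^3$, hence also of the leaves. They define a marker whose target is a fixed point of $g$.

Let $\mathcal M\subset\mathbb H^3$ be the preimage of a minimal set, let $z\in\mathcal M$, and let $k\ge1$. We claim there is a finite list of markers such that every leaf passing near $z$ carries, on either prescribed side, $k$ of them with distinct targets.

If the minimal set is a closed surface, apply the construction on both sides to $k$ elements of its fundamental group with distinct axes.

Otherwise, choose $\nu\subset\mathcal M$ with nontrivial stabilizer, and choose $\tau$ on a side where $\nu$ is not isolated in $\mathcal M$. Some open box $V$ meeting $\mathcal M$ then has all its leaves interior to the interval of the marker. By minimality, each point of $\mu(z)$ is within bounded distance of a translate of $V$ that meets $\mu(z)$. If the corresponding translated markers had only finitely many targets, $\mu(z)$ would lie in a bounded neighbourhood of finitely many lines. This is impossible, since leaves have exponential area growth and meet each box in at most one plaque. The claim follows.

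Let $H\subset\mu$ be a half-plane. It contains arbitrarily large discs. So there are points $y_n\in H$, arbitrarily far from its boundary geodesic, with translates converging to a point over a minimal set. Markers with distinct targets have distinct values. By the claim, $\mu$ carries $|F|+2$ markers with distinct targets whose directions from $y_n$ are separated by a definite angle. For large $n$, at most one of them has its value outside the ideal boundary of $H$. ∎

Fix a $\Gamma$-invariant metric on the space of leafwise unit vectors.

**Lemma 2.2.** *For each $\epsilon>0$ there is $\delta=\delta(\epsilon)>0$ with the following property. Let $\Sigma\subset\mathbb H^3$ be convex, with $d(x,\Sigma)\ge1/\delta$. Let $v$ be a path of leafwise unit vectors whose basepoint moves weakly monotonically in $\phi_{[-\delta,\delta]}(x)$. If the leafwise ray of every vector in $v$ meets $\Sigma$, then $\operatorname{diam}v\le\epsilon$.*

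*Proof.* Take counterexamples with $\delta_n\to0$. We may assume $x_n\to x$ and $\Sigma_n\to\xi\in S^2_\infty$. A subpath of $v_n$ of diameter at least $\epsilon/2$ is based in one closed side of $\mu(x)$. Along a subsequence, this side is fixed and the subpaths converge to a set containing an open arc of directions at $x$. They therefore meet a fixed marker with target different from $\xi$. But the rays to that marker miss $\Sigma_n$ for large $n$. ∎

**Lemma 2.3.** *The stabilizer of an ordered non-separated pair $(\nu,\nu')$ is trivial or cyclic.*

*Proof.* Take transversals $x_t,y_t$ with $x_0\in\nu$, $y_0\in\nu'$, and $\mu(x_t)=\mu(y_t)$ for $t>0$. As $t\to0$, the distance $d(x_t,y_t)$ stays bounded while $d_{\mathcal F}(x_t,y_t)\to\infty$. So the direction from $x_t$ to $y_t$ eventually avoids any given marker. By Lemma 2.1, it converges to a point of $\partial\nu$.

The avoidance is uniform as $y_0$ ranges over a compact path in $\nu'$, so the limit does not depend on $y_0$. It does not depend on $x_0$ either. The stabilizer thus acts freely and discretely on $\nu\cong\mathbb H^2$ and fixes an ideal point. ∎

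We may therefore assign to each ordered non-separated pair a point or a geodesic line of $\mathbb H^3$, equivariantly under $\Gamma$. We call it the *location* of the pair.

## 3. Ladders and funnels

A section is *tame* if, for every $x$ and $\epsilon$, the unit vectors pointing to it from $\phi_{[-\delta(\epsilon),\delta(\epsilon)]}(x)$, where defined, form a set of diameter at most $\epsilon$.

A *ladder* $\Delta$ consists of an open interval $I(\Delta)\subset L$ and two tame sections $p,q$ over it that are everywhere distinct. Its *rung* in the leaf $t\in I(\Delta)$ is the leafwise geodesic $\Delta_t$ from $p_t$ to $q_t$. We identify $\Delta$ with the union of its rungs, and write $\Delta_{\ge t}$ and $\Delta_{>t}$ for the evident subsets.

Fix $\epsilon_0$ small and put $\delta_0=\delta(\epsilon_0)/2$. Tameness gives:

**(3.1)** If $x\in\Delta$, each rung whose leaf meets $\phi_{[-2\delta_0,2\delta_0]}(x)$ passes within leafwise distance $1$ of that arc. If $x$ is the orthogonal projection of a third tame section to its rung, the projections of that section to these rungs are also within distance $1$ of the arc.

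A ladder is *upward complete* if, for every $x\in\Delta$, all leaves meeting $\phi_{[0,\delta_0)}(x)$ belong to $I(\Delta)$. In that case, a convergent sequence of points of $\Delta$ on increasing leaves has its limit in $\Delta$. A ladder is *complete* if the same condition holds with $\phi_{(-\delta_0,\delta_0)}(x)$. It is *$r$-complete at $y$* if this two-sided condition holds at every point joined to $y$ by a path in $\Delta$ of $d$-diameter at most $r$.

We say $\Delta_k\to P$ if each compact subinterval of $I(P)$ eventually lies in $I(\Delta_k)$ and the rungs converge uniformly over it. Tame sections are equicontinuous. Arzelà–Ascoli, applied over a maximal interval on which the two limit sections exist and are distinct, gives:

**(3.2)** If $\Delta_k$ is $r_k$-complete at $x_k$, with $r_k\to\infty$ and $x_k\to x$, then a subsequence converges to a complete ladder through $x$. In particular, the complete ladders meeting a compact set form a compact set.

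**Lemma 3.1.** *Let $P$ be a complete ladder.*

1. *$P$ is a properly embedded plane, and it does not lie in a bounded neighbourhood of a line.*
2. *Points on one rung at distance at most $r$ in $\mathbb H^3$ have leafwise distance bounded in terms of $r$ alone.*
3. *$P_{>t}$ contains points arbitrarily far from $P_t$.*

*Proof.* Completeness makes $P$ properly embedded. Each of its sides contains a half-plane of a leaf, and such a half-plane has infinite limit set by Lemma 2.1. If $P$ lay near a line, so would one of its sides. This proves (1).

If (2) failed, a limit of translated counterexamples would give a non-separated pair. By completeness both leaves would lie in the interval of one ladder, which is impossible.

If (3) failed, then by (2) the nearest-point maps $P_s\to P_t$, for $s>t$, would be coarse embeddings with uniform constants. A coarse embedding between lines is coarsely onto. So all these $P_s$ would meet a fixed ball, contrary to upward completeness. ∎

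A transversal $c$ in a ladder is *steep* if there are $\epsilon,b>0$ such that
$$y,z\in c,\quad \mu(y)\le\mu(z)\le\mu(\phi_\epsilon y)\quad\Longrightarrow\quad d(y,z)\le b .$$
A steep ray may ascend or descend.

**Definition.** A *funnel* with *tip* $\xi\in S^2_\infty$ is an upward complete ladder $\Delta$ such that, for each $t\in I(\Delta)$:

- **(F1)** $\Delta_{\ge t}$ is properly embedded;
- **(F2)** every proper path $[0,\infty)\to\Delta_{\ge t}$ accumulates at $\xi$;
- **(F3)** every steep proper ray in $\Delta_{\ge t}$ converges to $\xi$.

The implication (1)⇒(2) of Theorem A follows from the next two propositions.

**Proposition 3.2.** *If condition (2) of Theorem A fails then, after possibly reversing the co-orientation, some complete ladder is a limit of funnels.*

**Proposition 3.3.** *If some complete ladder is a limit of funnels, then any two leaves have a common lower bound.*

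## 4. A ruled spanning disc

Let $\gamma=[a,b]_{\mathcal F}$ lie in a leaf $\lambda$, with $d(a,b)\le6R$ and $R$ large. Implied constants are independent of $\gamma$ and $R$.

**Lemma 4.1.** *There are a disc $D$ whose boundary consists of $\gamma$ and another arc $\sigma$ from $a$ to $b$, a continuous map $u:D\to\mathbb H^3$ that is the identity on $\gamma$, and a closed convex set $\Sigma\supset u(\sigma)$, with the following properties.*

- **(D1)** *$\Sigma$ is the $O(\log R)$-neighbourhood of the convex hull of $O(R^2)$ points of $\mathbb H^3\cup S^2_\infty$.*
- **(D2)** *If $u(D)$ meets both leaves of a non-separated pair, then $\Sigma$ contains the location of the pair.*
- **(D3)** *$D\setminus u^{-1}(\Sigma)$ is foliated, tangentially to $\gamma$, by arcs called chords. Each chord maps homeomorphically onto an open leafwise geodesic segment with both ends in $\Sigma$.*
- **(D4)** *Call a path transverse to the chords a sweep. Along a sweep, the leaf moves weakly monotonically in $L$. In each leaf interior to its range, a sweep crosses a spanning chord. This means a chord contained in an arc of $D$ that has both ends on $\sigma$ and maps to a leafwise geodesic.*

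*Proof.* **Step 1: the path $\sigma$.** Choose points $a=x_1,\dots,x_m=b$ on $[a,b]$, with $3\le m=O(R)$, and put $\tau_i=\phi_{(-1,1)}(x_i)$. Take the points so close together that $\tau_i$ and $\tau_{i+1}$ are joined by a leafwise geodesic of length at most $1$, which we call a *connector*. Let $J_i$ be the interval of leaves meeting $\tau_i$. Cyclically consecutive intervals meet, since $\lambda\in J_1\cap J_m$.

For any cyclic sequence $J^1,\dots,J^k$ of open intervals, each meeting the next, the set $J^1\cap(J^2\cup\dots\cup J^k)$ is connected. If $k=3$, the three intervals therefore share a leaf. If $k\ge4$, two non-consecutive intervals meet. So we can triangulate the abstract $m$-gon in such a way that the three intervals of each triangle share a leaf.

Assign such a leaf to each triangle. To the outside of each boundary edge assign the leaf of its connector, or $\lambda$ for the edge $(m,1)$. Every edge $(i,j)$ now has two leaves assigned to it, both in $J_i\cap J_j$. They cut out an arc of $\tau_i$ and an arc of $\tau_j$. These $O(R)$ arcs and the connectors concatenate to a path from $a$ to $b$, which will be $u|_\sigma$.

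**Step 2: removing folds.** Take a finite set of leaves containing all the assigned ones, and cut the transverse arcs into *steps* at every intersection with this set. A *matching* is a pairing of the steps, non-crossing for their order along $\sigma$, in which paired steps traverse the same interval in opposite directions. Step 1 provides a matching.

The *length* of a matching over an interval $E$ is the sum, over all pairs of steps traversing $E$, of the leafwise distance between their lower ends. For the initial matching these lengths have a bound $\ell_0$ independent of the subdivision. Choose the subdivision so fine that the following holds. If two steps over one interval are within leafwise distance $\ell_0+2$ in some leaf, then the geodesics joining them in all the leaves are very close, and their lengths differ by less than $1$.

A matching cuts $D$ into *bands*, one for each pair of steps, and complementary *polygons*. Map each band to the family of leafwise geodesics joining its two steps. The boundary of each polygon then maps to a closed piecewise geodesic in one leaf. Its sides are sides of bands, connectors, or $\gamma$.

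A *fold* is a pair of sides of one polygon such that:

- their bands both lie above the leaf of the polygon, or both lie below it; and
- they contain segments of length $10$ that stay within $1/10$ of each other and are traversed in opposite directions.

The two bands of a fold lie over the same interval $E$. Indeed, their intervals start at the same leaf, lie along one short transversal, and contain no subdivision leaf in their interiors.

Let the two pairs of steps be $(A,A')$ and $(B,B')$, labelled so that $A,A',B,B'$ are in cyclic order. Replace them by $(A',B)$ and $(B',A)$. The result is again a matching. The doubled segment has been removed, so the length over $E$ drops by at least $1$, and the other lengths are unchanged. After finitely many replacements there are no folds.

**Step 3: the polygons and $\Sigma$.** A monogon can occur only at one of the $O(R)$ turning points of $\sigma$. The polygons and bands form a tree, so the polygons with at least three sides are cut by diagonals into $O(R)$ triangles in total.

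Map each triangle to the corresponding leafwise geodesic triangle, possibly degenerate. The points of tangency of its incircle span a *central triangle* of bounded diameter. Rule each of the three remaining *corners* by geodesic segments from its vertex to the central triangle. Collapse each bigon onto its side, ruling it by parallel copies of that side. Map each monogon to a point.

All leaves meeting $u(D)$ lie in $\bigcup J_i$. A non-separated pair in $J_i\times J_j$ is determined by an end of $J_i\cap J_j$, so there are at most $2m^2$ such pairs. Take the convex hull of their locations, of $a$ and $b$, and of one point in each central triangle. Let $\Sigma$ be its closed $K\log R$-neighbourhood, with $K$ a large constant.

Then $\Sigma$ contains $u(\sigma)$ and the central triangles, and (D1)–(D3) hold. Chords in bands are spanning.

It remains to show that a sweep cannot reverse direction when it crosses a polygon from one band to another. Corners become exponentially thin away from the central triangles. So near any point outside $\Sigma$, the $O(R)$ corners to be crossed have total width less than $1/10$, and the sequence of corners crossed is locally constant. The entry and exit sides thus run within $1/10$ of each other, in opposite directions, for length $10$. A reversal would be a fold. ∎

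A *lift within $r$* of a compact transversal $\tau$ is a sweep through the leaves of $\tau$ whose image is, at each moment, the point of its chord leafwise nearest to $\tau$, at distance at most $r$. Two lifts that start on the same chord and run through the same leaves cross the same chords, provided the leafwise segments between them avoid $\Sigma$.

**Lemma 4.2.** *Suppose $y\in D$ and $d(u(y),\Sigma)$ exceeds a constant independent of $D$. Then $\phi_{[0,2\delta_0]}(u(y))$ and $\phi_{[-2\delta_0,0]}(u(y))$ lift within $1$ starting at $y$, except that a lift stops if it runs into $\gamma$.*

*Proof.* The two transverse directions at $y$ lead, possibly across a polygon, upward and downward, unless they reach $\gamma$. Follow the nearest point. Apply Lemma 2.2 to a fixed neighbourhood of $\Sigma$ and to the directions of the two ideal endpoints of the chord. These directions stay nearly opposite, so the chord stays within distance $1$ and the lift stays away from $u^{-1}(\Sigma)$. The lift passes through each of the finitely many bands, corners and bigons at most once. It therefore reaches either $\gamma$ or the end of the transversal. ∎

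## 5. Construction of funnels

We need two more facts about these discs.

**Lemma 5.1.** *For all $r,\epsilon>0$ there is $\ell$, independent of the disc, with the following property. Let $y\in\mathbb H^3$ satisfy $d(y,\Sigma)\ge\ell$ and $\lambda\not\ge\mu(y)$. If $z,z'\in u(D)\cap B(y,r)$ lie on a common leaf $\mu\ge\mu(\phi_\epsilon y)$, then $d_{\mathcal F}(z,z')\le\ell$.*

*Proof.* Take counterexamples with $\ell\to\infty$, and translate them so that $y_k\to y$, $z_k\to z$ and $z_k'\to z'$. Then $\mu(z),\mu(z')$ are a non-separated pair.

Consider the short flow segments from $z_k$ to $\mu(z)$ and from $z_k'$ to $\mu(z')$. Apart from the final leaves, each leaf they meet lies between $\mu_k$ and some later $\mu_j$. For large $k$ such a leaf is above $\mu(\phi_{\epsilon/2}y)$, hence above $\mu(y_k)$, so it is not $\lambda_k$.

By Lemma 4.2, $u_k(D_k)$ meets both $\mu(z)$ and $\mu(z')$. By (D2), the sets $\Sigma_k$ contain the location of this fixed pair. This contradicts $d(y_k,\Sigma_k)\to\infty$. ∎

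Let $d_D(x,y)$ be the infimum of $\operatorname{diam}u(c)$ over paths $c$ in $D$ from $x$ to $y$.

**Lemma 5.2.** *For each $C>0$ there is a compact set $G\subset D$ with the following properties.*

- **(G1)** *$G$ contains a connected set joining $a$ to $b$ whose image lies within $C$ of $\gamma$.*
- **(G2)** *Each component $V$ of $D\setminus G$ misses $\sigma$, and its frontier in $D$ satisfies $\operatorname{diam}u(\operatorname{fr}V)\le4C$.*
- **(G3)** *If $x\in G$ and $d(u(x),u(\sigma))>11C$, there is $x'\in D$ with $d_D(x,x')\le21C$ and $d_D(x',\gamma)\ge C/2$.*

*Proof.* A *link* is a path in $D$ that meets $\gamma$ and has image of diameter at most $C$. Choose links $N_1,\dots,N_k$ with $a\in N_1$, $b\in N_k$, and consecutive links meeting. Take $k$ minimal, so that non-consecutive links are disjoint. Put $X=\bigcup N_i$. Let $G$ be the union of $X$ and the components of $D\setminus X$ that meet $\sigma$. Then (G1) holds, and $G\cap\gamma\subset X$.

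For (G2), embed $D$ in a sphere. Janiszewski's theorem says that if two compact sets have connected intersection, and neither separates two given points, then their union does not separate them. Apply it inductively to $\gamma\cup N_1\cup\dots\cup N_i$ and $\gamma\cup N_i\cup N_{i+1}$. It follows that some $N_i\cup N_{i+1}$ separates $V$ from $\sigma$ in $D$. The links of index at most $i-2$ or at least $i+3$ are joined to $\sigma$ in the complement of $N_i\cup N_{i+1}$. Hence $\operatorname{fr}V\subset N_{i-1}\cup\dots\cup N_{i+2}$.

Suppose (G3) fails at $x$. Then a path $c$ with image of diameter less than $C/2$ joins $x$ to a point $y\in\gamma$. This path meets some $N_i$.

Let $W$ be the component containing $x$ of the preimage of the open ball $B(u(x),10C)$. Let $Z$ be the frontier of the component of $D\setminus\overline W$ containing $\sigma$. By unicoherence of the disc, $Z$ is connected. It meets both components $\gamma^\pm$ of $\gamma\setminus\{y\}$. Each of its points has $d_D$-distance less than $C/2$ from $\gamma^+$ or $\gamma^-$, so some point is that close to both.

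This gives a link $N$ from $\gamma^-$ to $\gamma^+$ whose image lies at distance between $9C$ and $11C$ from $u(x)$. It separates $c\cup N_{i-1}\cup N_i\cup N_{i+1}$ from $\sigma$. So it meets a link of index at most $i-2$ and a link of index at least $i+2$. This contradicts the minimality of $k$. ∎

### Proof of Proposition 3.2

**Step 1: basepoints.** Take a leafwise segment that violates condition (2) for a very large $Q$. On the $\mathbb H^3$-segment with the same ends, let $o$ be a point at maximal distance $R$ from it. Move from $o$ a distance $2R$ in each direction, stopping at an endpoint if necessary, and pass to nearest points $a,b$ of the leafwise segment. We obtain $\gamma=[a,b]_{\mathcal F}$ with
$$d(a,b)\le6R,\qquad d(o,\gamma)\ge R,\qquad \angle_o(a,b)\ge1,$$
where $R$ is arbitrarily large.

Fix a large $C$, and take $D,u,\Sigma,G$ as above. We claim that, for $R$ large, $u(G)$ has a point at distance more than $R/2$ from $\Sigma$.

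By (D1), $\Sigma$ lies within $O(\log R)$ of a union of $O(R^2)$ rays from $o$. Consider the part of its $R/2$-neighbourhood outside $B(o,R-C)$. Seen from $o$, it is covered by discs whose angular diameters sum to at most $e^{C}R^{O(1)}e^{-R/2}$. These discs cannot cover the connected set in (G1), whose visual diameter is at least $1$. The claim follows.

Take a sequence of such data with $R_n\to\infty$, and let $x_n\in G_n$ maximize $d(u_n(x_n),\Sigma_n)$. Translate so that the points $u_n(x_n)$ are bounded. Take all limits along a nonprincipal ultrafilter; "almost all $n$" refers to it.

The convex sets $\Sigma_n$ converge to a point $\xi\in S^2_\infty$, and the normalized distance functions to them converge to a Busemann function. By the choice of $x_n$, every limit in $\mathbb H^3$ of points of $u_n(G_n)$ lies in a closed horoball $\mathcal H$ centred at $\xi$.

**Step 2: the limit ladder.** Choose $x_n'$ by (G3), and put $x'=\lim u_n(x_n')$. By Lemma 4.2 we may move $x_n'$ slightly so that its image lies on $\mu(x')$.

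Consider the compact transversals through $x'$ that, for some $r$ and almost all $n$, lift within $r$ through the chord of $x_n'$. Let $I$ be the set of leaves interior to these transversals. It is open and connected. By (D2) it contains no non-separated pair, so it is an interval.

Over a compact subinterval of $I$, the chords crossed do not depend on the transversal, for almost all $n$. By Lemma 2.2 their ideal endpoints converge uniformly to two tame sections. These define a ladder $\Delta$ over $I$. By Lemma 4.2 and (G3), it is $(C/2-O(1))$-complete at $x'$.

For a compact set $K\subset\Delta$, let $K_n\subset D_n$ consist of the points on these chords whose leafwise orthogonal projection to $\Delta$ lies in $K$. For almost all $n$, the projection $K_n\to K$ is onto and has connected fibres. Its distance from $u_n$ tends uniformly to $0$. In particular, $K_n$ is connected when $K$ is. By (D4), each fibre meets a spanning chord.

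Reversing the co-orientation if necessary, assume $\lambda_n\not>\mu(x')$ for almost all $n$. We show that $\Delta^+=\Delta_{>\mu(x')}$ is a funnel with tip $\xi$.

**Step 3: the funnel properties.** Upward lifts from $\Delta^+$ never reach $\lambda_n$. So $\Delta^+$ is upward complete, by Lemma 4.2.

Fix $t\in I(\Delta^+)$, and choose $y\in\Delta^+$ and $\epsilon>0$ with $\mu(\phi_\epsilon y)\le t$. Lemma 5.1 gives:

**(5.1)** For each ball there is a bound on the leafwise distance between two points of $u_n(D_n)$ that lie in this ball and on a common leaf $\ge t$. The bound holds for almost all $n$.

For (F1), take a bounded sequence in $\Delta_{\ge t}$. If its leaves have an increasing subsequence, upward completeness gives an accumulation point in $\Delta$. Otherwise its leaves subconverge in $I$, and (5.1) bounds its leafwise distance from a fixed transversal in $\Delta$. Again it accumulates in $\Delta$.

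*Claim.* Every proper path $c:[0,\infty)\to\Delta_{\ge t}$ has a compact initial arc $K$ such that $K_n$ meets $G_n$ for almost all $n$.

Suppose not. Then each $K_n$ lies, for almost all $n$, in the component $V_n$ of $D_n\setminus G_n$ containing the fibre over $c(0)$. That fibre is at bounded $d_{D_n}$-distance from $x_n\in G_n$. By (G2), the sets $u_n(\operatorname{fr}V_n)$ therefore lie in one fixed ball. For any $s$, extend a spanning chord through the fibre over $c(s)$ to $\sigma$. It crosses $\operatorname{fr}V_n$ on both sides of that fibre. By (5.1), $c(s)$ is at a distance from the ball that is bounded independently of $s$. This contradicts properness and proves the claim.

Applying the claim to the tails of $c$ shows that $c$ meets $\mathcal H$ at arbitrarily late times. This proves (F2).

For (F3), let $c$ be steep with constants $\epsilon,b$. Let $K$ be a compact subarc with top point $z$, such that $K_n$ meets $G_n$ for almost all $n$. We bound $d(z,\mathcal H)$ independently of $K$.

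Let $y_n$ be the highest point of $K$ whose fibre meets $G_n$. Then $d(y_n,\mathcal H)\to0$. We may assume $\epsilon<\delta_0$, so that $\mu(\phi_\epsilon y_n)\in I$. There are two cases.

- If $\mu(z)\le\mu(\phi_\epsilon y_n)$, then $d(y_n,z)\le b$.
- Otherwise, the part of $K_n$ above $y_n$ lies in a component $V_n$ of $D_n\setminus G_n$ whose frontier meets the fibre over $y_n$. Thus $u_n(\operatorname{fr}V_n)\subset B(y_n,4C+1)$. A spanning chord over $z$ extends to cross this frontier on both sides. Lemma 5.1 then bounds $d(y_n,z)$ in terms of $C$ and $\epsilon$.

This gives the required bound. By the claim, whether $c$ ascends or descends, all sufficiently late points of $c$ are tops of such arcs $K$. So $c$ eventually lies in a horoball centred at $\xi$. Being proper, it converges to $\xi$.

**Step 4: letting $C\to\infty$.** The same co-orientation works for a sequence $C\to\infty$. By (3.2), translates of the ladders $\Delta$ subconverge to a complete ladder $P$, and some $P_{>t}$ is a limit of funnels. By Lemma 3.1(3), choose points of $P_{>t}$ farther and farther from $P_t$, and translate them into a compact set. By (3.1) and (3.2), the corresponding translates of $P_{>t}$ subconverge to a complete ladder. This ladder is a limit of funnels. ∎

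## 6. Funnels prevent negative branching

We now prove Proposition 3.3.

**Lemma 6.1.** *Funnels with different tips are disjoint.*

*Proof.* Let $\Delta,\Delta'$ have sections $p,q$ and $p',q'$, and put $J=I(\Delta)\cap I(\Delta')$. By (3.1), the orthogonal projection of a section of one ladder to the rungs of the other is steep on any interval where it is defined.

Suppose $p=p'$ on some but not all of $J$. Then there is $t_1\in J$ where they agree, next to an open interval where they differ. As $t\to t_1$ in that interval, the projections of $p'$ to $\Delta$ and of $p$ to $\Delta'$ go to infinity in the leaves, while staying a bounded distance apart. By (F1) and (F3), the tips coincide, a contradiction. The same applies to the other three pairs of sections.

Consequently, if the funnels meet, their rungs either cross in every leaf of $J$ or coincide in every leaf of $J$.

Suppose they cross. The projection of $p'$ to $\Delta_t$ is within a universal distance of the projection of $p$ or of $q$ to $\Delta'_t$. All three projections are within bounded leafwise distance of both rungs. They leave every compact set as $t\to\sup J$, since otherwise upward completeness would extend $J$. By (F3), the tips coincide.

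Suppose the rungs coincide. The common ladder over $J$ is upward complete. Start at a point $y_0$ on it, project $\phi_{[0,\delta_0/2]}(y_0)$ leafwise to the ladder, let $y_1$ be the top end, and repeat. This produces a steep ray. It is proper because no two $y_i$ can be very close. Again (F3) shows that the tips coincide. ∎

The complete ladders that are limits of funnels form a closed $\Gamma$-invariant set, nonempty by hypothesis. By (3.2) it contains a minimal nonempty closed invariant subset $\mathcal U$.

**Lemma 6.2.** *Let $P\in\mathcal U$.*

1. *For any finite $F\subset S^2_\infty$, $P$ is a limit of funnels with tips outside $F$.*
2. *No funnel, and no member of $\mathcal U$, meets both open sides of $P$.*

*Proof.* Let $\mathcal O$ be an open neighbourhood of $P$, and put $A=\{h\in\Gamma:hP\in\mathcal O\}$. Fix $o\in\mathbb H^3$. By minimality and compactness, $P$ lies in a bounded neighbourhood of $A^{-1}o$.

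Suppose some $\xi$ satisfied $A\xi\subset F$. Then $A$ would lie in finitely many cosets of the stabilizer of $\xi$, which is trivial or cyclic. So $P$ would lie near a line, contrary to Lemma 3.1. Since $F$ is finite, there are therefore $h_1,\dots,h_k\in A$ such that no point is sent into $F$ by all of them. If a funnel $\Delta$ is close enough to $P$, every $h_i\Delta$ lies in $\mathcal O$, and one has its tip outside $F$. This proves (1).

A compact path joining the two open sides of $P$ has odd intersection number with a large compact rectangle in $P$. So every nearby path meets every ladder near $P$. Now (2) follows from (1) and Lemma 6.1. ∎

Thus any two members of $\mathcal U$ have disjoint open sides, for a suitable choice of sides. The set $Y=\bigcup\mathcal U$ is closed and meets each leaf in a geodesic lamination, possibly empty. By completeness and (3.2), these laminations vary continuously on compact sets.

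**Lemma 6.3.** *No rung of a member of $\mathcal U$ is invariant under a nontrivial element of $\Gamma$. No leafwise geodesic arc transverse to the rungs is contained in $Y$.*

*Proof.* Suppose $g\ne1$ preserves a rung $P_t$. Choose a funnel $\Delta$ near $P$ whose tip is not fixed by $g$. The ends of $P_t$ converge to the fixed points of $g$ in $S^2_\infty$. So, by (F2), $\Delta_t$ shares no endpoint with $P_t$. By Lemma 6.2 it does not cross $P_t$. But a geodesic sufficiently close to the axis of $g$, with both endpoints strictly on one side of it, crosses its $g$-translate. This contradicts Lemma 6.1.

Suppose a transverse arc lies in $Y$. The rungs through it foliate a region containing a half-plane. Go deep into that half-plane and take a limit of translates. We obtain a leaf whose lamination consists of all the geodesics with one common endpoint. Such leaves form a closed invariant set, so one of them is stabilized by some $g\ne1$. Then $g$ fixes the common endpoint and its axis is a rung, contrary to the first assertion. ∎

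A *gap* is a component of $\mu\setminus Y$, where $\mu$ is a leaf meeting $Y$. Gaps exist by Lemma 6.3. An *edge* is a boundary geodesic of a gap, co-oriented toward that gap.

**Lemma 6.4.** *Gaps are ideal polygons with a bounded number of edges. Each edge lies on a ladder $S\in\mathcal U$, its boundary ladder, all of whose rungs are edges with consistent co-orientation. Some $g\ne1$ preserves $S$ and its sides and acts freely on $I(S)$. The boundary ladders of one gap all have the same interval.*

*Proof.* By continuity of the laminations, a gap and any one of its edges continue uniquely to nearby leaves. This makes the set $\mathcal E$ of edges a 1-manifold, mapping to $L$ by a local homeomorphism. By Lemma 3.1(2), a sequence of rungs has at most one limit geodesic, so $\mathcal E$ is Hausdorff. Each component $S$ is thus a continuous family of edges over an interval $I(S)$.

*Periodicity.* Call a point of an edge *$\epsilon$-thick* if the gap contains the open half-disc of radius $\epsilon$ centred there. A limit of $\epsilon$-thick points is an $\epsilon$-thick point, and the corresponding edges converge in $\mathcal E$. So the $\epsilon$-thick points form a compact set modulo $\Gamma$. Every edge bounds an ideal triangle in its gap, and hence has a $\frac12$-thick point.

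It follows that $\mathcal E$ has finitely many orbits of components, and that the stabilizer of $S$ acts cocompactly on $I(S)$. The action is free by Lemma 6.3. By Hölder's theorem the stabilizer is abelian, hence infinite cyclic. It acts properly on $I(S)$, so the $\epsilon$-thick points of $S$ over a compact subinterval form a compact set.

*Finitely many edges.* Each end of an edge is shared with another edge of the gap. Otherwise ideal points of the gap would accumulate at that end, and the triangles they span with the edge would give $\frac12$-thick points going to infinity. For the same reason, two edges sharing an endpoint continue to share it in nearby leaves.

Passing to the next edge around the gap is therefore an equivariant homeomorphism of $\mathcal E$ over $L$. It takes $S$ to a component with the same interval and the same stabilizer. Only finitely many components have a given stabilizer, since there are finitely many orbits and a nontrivial cyclic subgroup of $\Gamma$ has finite index in its normalizer. So the chain of edges closes up, and its length is bounded.

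*$S$ belongs to $\mathcal U$.* The gaps along $S$ have connected union, disjoint from $Y$. For $P\in\mathcal U$, call the open side missing this union the *outer side*. Observe that if $P$ contains an edge of $S$, so does every member of $\mathcal U$ with a larger outer side.

Take closely spaced leaves $t_1<\dots<t_k$ in a compact subinterval of $I(S)$. Suppose $P\in\mathcal U$ contains the edges at $t_1,\dots,t_i$, and $P'\in\mathcal U$ contains the edge at $t_{i+1}$. By tameness their outer sides overlap. By Lemma 6.2 these sides are nested, and the ladder with the larger one contains all $i+1$ edges. By induction and (3.2), some $P\in\mathcal U$ contains $S$.

If $I(S)$ had an endpoint in $I(P)$, the rung there would be the unique limit of the edges at that end. It would be invariant under the stabilizer of $S$, contrary to Lemma 6.3. Thus $S=P$. ∎

Say that two ladders have the same *lower end* if their intervals agree below some common leaf.

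**Lemma 6.5.** *The lower end is locally constant on $\mathcal U$.*

*Proof.* Let $S$ be a boundary ladder, with $g$ as in Lemma 6.4 moving $I(S)$ upward. Choose a positive transversal $c:\mathbb R\to S$ with $c(s+1)=gc(s)$, and write $t(s)=\mu(c(s))$. For a ladder $\Delta$, let $\theta(s)$ be the leafwise distance from $c(s)$ to $\Delta_{t(s)}$, when defined. Let $\mathcal O$ be the open set of ladders for which $\theta$ is defined and less than $1/10$ on $[0,1]$.

Let $\Delta\in\mathcal O$ be a funnel whose tip is not fixed by $g$. Then $\Delta$ and $g\Delta$ are disjoint and lie in the same closed side of $S$. If both pass within $1/10$ of $c(s+1)$, their rungs there are nested. Hence
$$\theta(s+1)\ne\theta(s)\quad\text{whenever both are less than }1/10.$$

Suppose $\theta(1)<\theta(0)$. By continuity, $\theta(s+1)<\theta(s)$ persists as $s$ increases, so $\theta\le\max_{[0,1]}\theta$. By (F1), $\theta$ remains defined for all $s\ge0$. Then $\Delta$ contains an ascending proper path converging to a fixed point of $g$. This contradicts (F2).

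So $\theta(0)<\theta(1)$, and the same bound on $\theta$ persists as $s$ decreases. Let $t\in I(\Delta)$ lie below $t(0)$. If $t(s)$ never reached $t$, then (F1) would give a proper path in $\Delta_{\ge t}$ following $c(-\infty,0]$. This again contradicts (F2). Hence every leaf of $I(\Delta)$ below $t(0)$ is some $t(s)$, and $\theta(s)\le1/10$ there.

By Lemma 6.2(1), the last statement passes to each $P\in\mathcal U\cap\mathcal O$. Since $P$ is complete and stays near $c$, its interval also contains every $t(s)$ with $s\le0$. So $P$ and $S$ have the same lower end. Finally, $S\in\mathcal O$, so by minimality the translates of $\mathcal O$ cover $\mathcal U$. ∎

### Proof of Proposition 3.3

We first show that members of $\mathcal U$ meeting a common leaf $\mu$ have the same lower end. Suppose $P_0,P_1$ do not, and choose disjoint open sides $O_0,O_1$ of them.

The members of $\mathcal U$ separating $O_0$ from $O_1$ all meet a fixed compact arc in $\mu$. They form a compact Hausdorff set. It is linearly ordered by inclusion of the side containing $O_0$, and the order relation is closed. By Lemma 6.5 we may therefore replace $P_0,P_1$ by a consecutive pair with different lower ends. Then no third member of $\mathcal U$ separates $O_0$ from $O_1$.

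The rungs of $P_0$ and $P_1$ differ in some common leaf, since otherwise their common part would be open and closed in both. By Lemma 6.3, a geodesic arc between these two rungs crosses a gap. Let $S_0,S_1$ be the boundary ladders of the edges where it enters and leaves. Their outer sides are disjoint.

The set $O_i$ overlaps the outer side of $S_i$, and both miss the gap, so they are nested. If $O_i$ is the larger, then $P_i$ contains every rung of $S_i$ and so equals $S_i$. In either case, $O_i$ lies in the outer side of $S_i$. Thus the distinct ladders $S_0,S_1$ both separate $O_0$ from $O_1$, and they must be $P_0,P_1$. But $I(S_0)=I(S_1)$ by Lemma 6.4. This is a contradiction.

The set of leaves meeting $Y$ is open. It is also closed, because by Lemma 6.4 each point of such a leaf is within bounded leafwise distance of $Y$. So every leaf meets $Y$.

Assign to each leaf the lower end of the members of $\mathcal U$ that meet it. This assignment is locally constant on $L$, hence constant. Any two leaves therefore lie in intervals with the same lower end, and so have a common lower bound. ∎

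## 7. Proofs of the theorems

**Lemma 7.1.** *For each $r$ there is $T$ such that, for every $x$, each side of $\mu(x)$ contains a ball of radius $r$ within distance $T$ of $x$.*

*Proof.* By symmetry we treat the negative side. Fix a leaf $\mu$ and a closed ball $B$ of radius $r$.

If there is no positive branching, the leaves meeting $B$ have a common upper bound. So they lie below some translate of $\mu$.

If there is positive branching, there are two leaves with disjoint positive sides and a common lower bound. Put a translate of $\mu$ above each, and another below that bound. It follows that the positive side of $\mu$ contains two, and hence arbitrarily many, disjoint translates of itself. Only boundedly many of these meet $B$, since a foliation box meets at most one of their boundary leaves.

In both cases a translate of $B$ lies on the negative side of $\mu$. A ball on the negative side of $\mu(\phi_{-1}x)$ is on the negative side of every leaf passing near $x$. Cocompactness now gives a uniform $T$. ∎

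**Proof of Theorem A.** Propositions 3.2 and 3.3 give (1)⇒(2), and (2) makes every leaf quasiconvex.

A quasiconvex leaf is at finite Hausdorff distance from its convex hull. By Lemma 7.1, each of its sides contains a point outside that hull, and therefore contains a half-space.

Suppose finally that some leaf $\mu$ has a half-space on each side. Its positive side then lies in a half-space, and so is disjoint from one of its own translates. The two corresponding leaves have no common upper bound. Similarly, two leaves have no common lower bound. So (1) holds. ∎

**Proof of Theorem B.** Fenley proved continuous extension for $\mathbb R$-covered foliations and for foliations with one-sided branching [Fen12, Theorems G and H]. Suppose the branching is two-sided.

Let $p\in\partial\mu$, and take half-planes $H_k\subset\mu$ forming a nested neighbourhood basis at $p$. Since $\mu$ is properly embedded, the $H_k$ leave every compact subset of $\mathbb H^3$. Each $H_k$ is leafwise convex. By Theorem A(2), the $\mathbb H^3$-segments with both ends in $H_k$ also leave every compact set. So the Euclidean diameters of the $H_k$ in the ball model tend to $0$. Sending $p$ to their common limit point defines the continuous extension. ∎

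**Proof of Theorem C.** If $\mathcal F$ is $\mathbb R$-covered, every leaf has limit set $S^2_\infty$ [Fen98]. If the branching is one-sided, no leaf does [Fen12, Theorem H]. If it is two-sided, no leaf does, by Theorem A(4).

In the two-sided case, let $\zeta$ be a limit point of a leaf $\mu$, and let $x\in\mu$. The $\mathbb H^3$-ray from $x$ to $\zeta$ stays uniformly close to $\mu$. By Lemma 7.1 and uniform quasiconvexity, each point of this ray is within uniform distance of a half-space missing $\mu$. Thus, in the visual metric from $x$, each small disc of radius $r$ about $\zeta$ contains a disc of radius $cr$ missing the limit set, with $c>0$ independent of $\mu$ and $\zeta$. The limit sets are uniformly porous, so their Hausdorff dimensions are bounded away from $2$. ∎
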